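\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Transparent potentials with compact support]{Transparent potentials with compact support and the range of the fixed energy scattering map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$ and at every energy we construct nonzero, real, compactly supported potentials in weak $L^{n/2}$ which scatter no wave at all. No such potential exists in $L^{n/2}$. More generally, we show that every unitary operator with the reciprocity and Paley--Wiener properties is the scattering matrix of a potential in this class. Likewise, every real analytic symmetric perturbation of the free Dirichlet-to-Neumann map of a ball is attained.
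\end{abstract}

\maketitle

\section{Introduction}

The stationary Schr\"odinger equation at energy $E\in\R$ is
\begin{equation}\label{e:S}
-\Delta u+qu=Eu .
\end{equation}
Throughout the paper $n\ge3$, and $q$ is a real integrable function with compact support in an open ball $B\subset\R^n$ centered at the origin. A \emph{solution} is a function $u\in L^1_{loc}$ with $qu\in L^1_{loc}$ which satisfies \eqref{e:S} in the sense of distributions. Solutions of the free equation ($q=0$) are called \emph{waves}.

Two objects record what can be seen of $q$ from the outside. If the Dirichlet problem in $B$ is uniquely solvable, there is the Dirichlet-to-Neumann map $\Lambda_q:u|_{\partial B}\mapsto\partial_\nu u|_{\partial B}$. If $E>0$, there is the scattering matrix. To define it, let $\Gamma^+$ be the outgoing fundamental solution of $-\Delta-E$ and set
\[
\E g(x)=c_E\int_{\mathbb S^{n-1}}e^{i\sqrt E\,\omega\cdot x}g(\omega)\,d\omega ,
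\]
with $c_E>0$ chosen so that $\E\E^*$ is the convolution with $\operatorname{Im}\Gamma^+$. Then
\begin{equation}\label{e:LS}
\mathbf Sg=g-2i\,\E^*(qu),\qquad\text{where}\quad u+\Gamma^+*(qu)=\E g .
\end{equation}
For bounded $q$ the operator $\mathbf S$ is unitary on $L^2(\mathbb S^{n-1})$, and $\mathbf S-I$ has the kernel
\begin{equation}\label{e:PW}
\iint e^{i\sqrt E\,(\omega\cdot y-\theta\cdot x)}\,d\mathfrak m(x,y),
\end{equation}
where $\mathfrak m$ is a complex measure which is symmetric in $(x,y)$ and compactly supported in $B\times B$. The symmetry expresses reciprocity, and the support condition is of Paley--Wiener type.

We call $q$ \emph{transparent} at energy $E$ if the following holds in every ball $B'\supset\overline B$: each solution agrees outside $B$ with a wave in $B'$, and each wave in $B'$ agrees outside $B$ with exactly one solution. A transparent potential has the Cauchy data of the zero potential, and $\mathbf S=I$ if $E>0$. We consider two questions.
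\begin{enumerate}
\item[(a)] Can a nonzero potential with compact support be transparent?
\item[(b)] Which operators are scattering matrices, or Dirichlet-to-Neumann maps, of potentials with compact support?
\end{enumerate}
The search for transparent potentials goes back to Regge, Newton and Sabatier \cite{Regge,Newton,Sabatier}; see \cite{GN2} for a survey. For regular potentials the answer to (a) is negative. By the theorem of Sylvester and Uhlmann \cite{SU}, as extended by Lavine and Nachman (see \cite{DKS}), two potentials in $L^{n/2}$ with the same Dirichlet-to-Neumann map coincide. In (b) the data depend on $2n-2$ variables and the potential on only $n$, so one expects many constraints besides the obvious ones.

We answer both questions immediately below $L^{n/2}$. Let $\Gamma_0$ be the Newton kernel and let $\|q\|_{\K}=\sup(\Gamma_0*|q|)$ be the Kato norm. We fix an exponent $1\le s<\frac n2$ and distinguish two types of potentials:
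\begin{enumerate}
\item[(A)] $q\in L^{n/2,\infty}$;
\item[(B)] $\|q\|_\K<\infty$, and every solution in $B$ belongs to $H^1_{loc}$.
\end{enumerate}
In all the statements below \emph{type {\rm(A)} can be achieved for every $s<\frac n2$, and type {\rm(B)} for every $s<\frac n2-\frac14$}.

\begin{theorem}\label{t:main}
Let $E\in\R$ and $\varepsilon>0$, and let $V$ be a bounded real function with compact support in $B$. There is a real potential $q$ of the chosen type, with compact support in $B$, such that
\begin{itemize}
\item $q=V$ on a ball containing $\operatorname{supp}V$;
\item $\|q-V\|_{L^s}<\varepsilon$;
\item $q$ is transparent at energy $E$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:range}
In each of the following two cases there is a real potential $q$ of the chosen type, with compact support in $B$ and arbitrarily small $L^s$ norm, which has the stated property.
\begin{enumerate}
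\item[(i)] Let $E>0$, and let $\mathbf S$ be a unitary operator such that $\mathbf S-I$ has a kernel of the form \eqref{e:PW}. Then the equation in \eqref{e:LS} is uniquely solvable for every $g$, and $\mathbf S$ is the scattering matrix of $q$.
\item[(ii)] Let $E=0$, and let $\mathbf A$ be an operator on $\partial B$ whose kernel is real, symmetric and real analytic. Then the Dirichlet problem is uniquely solvable for all data in $H^{1/2}(\partial B)$, and $\Lambda_q=\Lambda_0+\mathbf A$.
\end{enumerate}
\end{theorem}

By the uniqueness theorem quoted above, $L^{n/2,\infty}$ cannot be replaced by $L^{n/2}$ in Theorem \ref{t:main}.

The transparent potentials of \cite{Regge,Newton,Sabatier}, and the planar Schwartz class examples of Grinevich and Novikov \cite{GN1}, do not have compact support. Exponential decay already excludes regular examples \cite{Novikov}, and finite sums of point interactions are treated, again with a negative answer, in \cite{KuoNovikov}. Greenleaf, Kurylev, Lassas and Uhlmann \cite{GKLU} constructed bounded, compactly supported potentials which are \emph{approximately} transparent.

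Chen, Jiang, Liu and Tao \cite{CJLT} recently showed that uniqueness fails below $L^{n/2}$. They find two potentials with equal data, all of whose solutions vanish in an inner region. Here we prescribe the data themselves, and we use no such shielding. The preprint \cite{Corner} is also concerned with the regularity of transparent scatterers. It contains a planar construction of radial potentials matching finitely many free modes, which is close in spirit to Lemma \ref{l:cell}(a) below. We have seen only part of it and cannot compare its results with ours in full.

\begin{remark}
In type (B) the Schur test gives $\int|q|\psi^2\le\|q\|_\K\int|\nabla\psi|^2$, so the solutions and the map $\Lambda_q$ are the usual variational ones. We do not know whether type (B) can be achieved for $\frac n2-\frac14\le s<\frac n2$. The coating $q-V$ in Theorem \ref{t:main} depends on $V$ and on $E$, and we do not claim that $-\Delta+q$ is bounded below.
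\end{remark}

\subsection{Nonlocal interactions and the $h$-principle}
Theorem \ref{t:range} is an $h$-principle: at low regularity only the formal obstructions remain. As in Nash's construction of isometric embeddings \cite{Nash}, we proceed in stages. At each stage the error is a symmetric bilinear form. We split it into forms of rank one and realize each of these by its own perturbation. A stage loses fixed powers of the small parameters. As in \cite{DS}, these losses are absorbed by making the errors decay at a double exponential rate.

The difficulty is that a small potential $p$ contributes, to first order, only the \emph{local} form $\int p\,hh'$ of two incident waves. The error, instead, contains terms such as $h(x_1)h'(x_2)$ with $x_1$ far from $x_2$. We produce these with a ring of $N$ tiny resonant cells passing through both points. Each cell is invisible to high order, like the structures of \cite{AKLL}. Neighboring cells nevertheless interact, and the ring carries one collective mode which can be coupled to $x_1$ and $x_2$.

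\subsection{The two exponents}
Suppose that the cells have radius $r$ and resonate in the multipole of order $k$. A smooth wave excites them with strength $r^k$, while neighbors are coupled with strength about $(Nr)^{2k}$. We need the second quantity to dominate, that is $r\gg N^{-2}$. Since the ring has $\int|p|^s\sim Nr^{n-2s}$, this leads to $s<\frac n2-\frac14$.

To reach $\frac n2$ we replace each ring by a cloud of much smaller wells, at the cost of the $H^1$ bounds. This step adapts two known devices: the approximation of point interactions by resonant wells \cite{AGHH}, and that of potentials by many point interactions \cite{FHT}. Concentration below $L^{n/2}$ was used in \cite{KN,KT} to disprove unique continuation.

\section{The iteration}\label{s:iteration}

\subsection{Notation}
Functions are real until Section \ref{s:range}. We write $B_R$ for the ball of radius $R$ about the origin, $\HH_R$ for the space of bounded waves in $B_R$ with the supremum norm, and $\|T\|_R$ for the norm of a bilinear form on $\HH_R$. We fix a real radial fundamental solution $\Gamma$ of $-\Delta-E$ and a kernel
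\[
G(x,y)=\Gamma(x-y)+S(x,y),
\]
where $S$ is smooth and symmetric on $B_1\times B_1$ and is a wave in each variable. Kernels and their integral operators are denoted by the same letter, and $G_z=G(\cdot,z)$. We study the equation
\begin{equation}\label{e:int}
u+G(qu)=h .
\end{equation}

Let $q$ be bounded, with compact support in $B_{R'}$, $R'<1$. We call $q$ \emph{regular} if \eqref{e:int} with $h=0$ has only the trivial solution. Integrable solutions are bounded, as one sees by iterating the equation. By the Fredholm alternative a regular $q$ gives a unique solution $u_h$ for each $h\in\HH_{R'}$. We set
\[
\M_qh=qu_h,\qquad T_q(h,h')=\int h'\,\M_qh .
\]
The form $T_q$ is symmetric, because it equals $\int qu_hu_{h'}+\int qu_h\,G(qu_{h'})$. If $h$ is a wave in a larger ball, then
\begin{equation}\label{e:outside}
u_h(z)=h(z)-T_q(h,G_z)\qquad\text{for }|z|>R'.
\end{equation}
Moreover, for a sphere $\Sigma=\partial B_{R''}$ in that ball with $R'<R''<1$, Green's formula gives
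\begin{equation}\label{e:Green}
h(x)=\int_\Sigma\big(G_x\,\partial_\nu u_h-u_h\,\partial_\nu G_x\big)\qquad\text{for }x\in B_{R''}.
\end{equation}

A \emph{sum of wells} is a function which vanishes outside finitely many disjoint balls, whose radii $r_i$ are distinct powers of $2$, and which is bounded by $C(n)r_i^{-2}$ on the $i$th ball. We put $X=L^1$ in case (A) and $X=L^1\cap H^{-1}$ in case (B), and we write $\|\M\|_R$ for the norm of an operator from $\HH_R$ to $X$.

\subsection{The iterative scheme}
Fix $0<R_0<R<1$, a regular $V$ with compact support in $B_{R_0}$, and a bounded symmetric bilinear form $T_*$ on $\HH_{R_0}$. Both theorems of the introduction follow from the next one.

\begin{theorem}\label{t:general}
There is a potential $q$ such that $q-V$ has compact support in $\{R_0<|x|<R\}$ and arbitrarily small $L^s$ norm, and such that the following holds. For every $h\in\HH_R$, equation \eqref{e:int} has exactly one solution with $qu\in L^1$, and
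\[
\int qu\,h'=T_*(h,h')\qquad\text{for all }h'\in\HH_R .
\]
In case {\rm(A)} we have $q\in L^{n/2,\infty}$. In case {\rm(B)} we have $\|q\|_\K<\infty$ and $u\in H^1_{loc}$.
\end{theorem}

The first of the following two propositions starts the iteration, and the second is the inductive step.

\begin{proposition}\label{p:start}
Let $R_0<R_1<R$ and $\eps>0$. There is a bounded $p$ with compact support in $\{R_0<|x|<R_1\}$ and $\|p\|_{L^s}\le\eps$, such that $V+p$ is regular and $\|T_{V+p}-T_*\|_{R_1}\le\eps$. In case {\rm(A)} it is a sum of wells.
\end{proposition}

\begin{proposition}\label{p:stage}
There are positive constants $\gamma,\eps_0,C$, depending only on $n,s,E,G,R_0,R$ and $T_*$, with the following property. Let $0<\eps\le\eps_0$, $\eta=\eps^\gamma$ and $R_0\le R'\le R-4\eta$. Let $q$ be regular, with compact support in $B_{R'}$ and $\|T_q-T_*\|_{R'}\le\eps$.

Then there is a bounded $p$, supported in $\{R'+\eta<|x|<R'+3\eta\}$, such that $q+p$ is regular and
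\begin{align}
\|T_{q+p}-T_*\|_{R'+4\eta}&\le\eps\eta,\label{e:st1}\\
\|\M_{q+p}-\M_q\|_{R'+4\eta}&\le\eta\,(1+\|\M_q\|_{R'}),\label{e:st2}\\
\|p\|_{L^1}+\|p\|_{L^s}&\le\eta^n.\label{e:st3}
\end{align}
If $\tilde q$ is supported in $B_R$ and equals $p$ on $B_{R'+4\eta}\setminus B_{R'}$, and if $u=-G(\tilde qu)$ with $\tilde qu\in L^1$, then
\begin{equation}\label{e:st4}
\|pu\|_{L^1}\le\eta^n\|\tilde qu\|_{L^1}.
\end{equation}
In case {\rm(A)}, $p$ is a sum of wells whose radii are as small as we wish. In case {\rm(B)}, $\|p\|_\K\le C$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:general}]
{\bf Step 1. The potential.} Fix $R_1\in(R_0,R)$ and a small $\eps_1$, and set
\[
\eps_{j+1}=\eps_j^{1+\gamma},\qquad\eta_j=\eps_j^\gamma,\qquad R_{j+1}=R_j+4\eta_j .
\]
Since $\sum\eta_j\to0$ as $\eps_1\to0$, we may assume $\lim R_j<R$. Proposition \ref{p:start} gives $q_1$, and Proposition \ref{p:stage} gives $q_{j+1}=q_j+p_j$, with $\|T_{q_j}-T_*\|_{R_j}\le\eps_j$ for all $j$. Let $q=q_1+\sum p_j$. By \eqref{e:st3}, $\|q-V\|_{L^s}$ tends to zero with $\eps_1$.

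In case (A) we take all the radii distinct. Then
\[
|\{|q-V|>\tau\}|\le C\sum_{r_i^2<C/\tau}r_i^n\le C\tau^{-n/2}.
\]
In case (B) we have $\Gamma_0*|p_j|\le C$ everywhere, and $\Gamma_0*|p_j|\le C\eta_j^2$ outside $B_{R_{j+1}}\setminus B_{R_j}$ by \eqref{e:st3}. Hence $\|q\|_\K<\infty$.

\medskip
{\bf Step 2. Existence.} By \eqref{e:st2} the norms $\|\M_{q_j}\|_{R_j}$ are bounded, and for $h\in\HH_R$ the sources $\mu_j=\M_{q_j}h$ converge in $X$ to some $\mu$. Thus $u_j=h-G\mu_j$ converges in $L^1(B_R)$ to $u=h-G\mu$. Passing to the limit almost everywhere along a subsequence in $\mu_j=q_ju_j$, we get $\mu=qu$. Also
\[
\int\mu h'=\lim T_{q_j}(h,h')=T_*(h,h').
\]
In case (B) we have $\mu\in H^{-1}$, so $u\in H^1_{loc}$.

\medskip
{\bf Step 3. Uniqueness.} Let $u=-G(qu)$ with $qu\in L^1$. Then $q_ju=\M_{q_j}h_j$, where $h_j=-\sum_{i\ge j}G(p_iu)$. By \eqref{e:st4},
\[
\|h_j\|_{\HH_{R_j}}\le C\sum_{i\ge j}\eta_i^{2-n}\eta_i^n\,\|qu\|_{L^1}\longrightarrow0 .
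\]
Therefore $q_ju\to0$ in $L^1$. It follows that $qu=0$ and $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By unique continuation, the Dirichlet eigenvalues of $-\Delta$ and of $-\Delta+V$ in a ball decrease strictly with its radius. So there is a concentric ball containing $\overline B$ in which $E$ is an eigenvalue of neither operator. After rescaling, this ball is $B_1$. Let $G$ be the Dirichlet Green function of $-\Delta-E$ in $B_1$, so that $V$ is regular. Apply Theorem \ref{t:general} with $T_*=0$ and $\operatorname{supp}V\subset B_{R_0}\subset\overline B_R\subset B$.

Let $u$ solve \eqref{e:int} with $h\in\HH_R$. Then $qu$ annihilates $\HH_R$. Testing with $S(\cdot,z)$ and $\Gamma(\cdot-z)$, we find that $S(qu)=0$ and that $\Gamma(qu)$ vanishes outside $\overline B_R$. If $h$ is a wave in $B'\supset\overline B$, then $h-\Gamma(qu)$ is therefore a solution in $B'$ which equals $h$ outside $B$.

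Conversely, a solution $u$ in $B$ satisfies \eqref{e:int} with $h=u+G(qu)\in\HH_R$. In particular it is in $H^1_{loc}$ in case (B). If $u$ is a solution in $B'$, the wave $u+\Gamma(qu)$ extends $h$ to $B'$ and equals $u$ outside $B$. Finally, if $u$ vanishes outside $B$, this wave is zero, and $u=0$ by uniqueness.
\end{proof}

\subsection{Plan of the remaining sections}
Section \ref{s:cells} describes a single cell. In Section \ref{s:rings} we state Proposition \ref{p:ring}, which realizes one form of rank one, and we define the ring. That proposition is proved in Section \ref{s:estimates} in case (B), and in Section \ref{s:wells} in case (A). Propositions \ref{p:start} and \ref{p:stage} are derived from it in Section \ref{s:props}. Theorem \ref{t:range} is proved in Section \ref{s:range}.

\section{Resonant cells}\label{s:cells}

Fix an integer $k\ge2$, on which the constants of this section may depend. We work at unit scale, with
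\[
H_r=-\Delta-Er^2,\qquad\Gamma_r(x)=r^{n-2}\Gamma(rx),
\]
and waves are now solutions of $H_rh=0$. The expansions of the Bessel functions at the origin show that $\Gamma_r\to\Gamma_0$ in $C^\infty_{loc}(\R^n\setminus\{0\})$ as $r\to0$, and that
\begin{equation}\label{e:Gamma}
|\nabla^j\Gamma_r(x)|\le C_j|x|^{2-n-j}\qquad\text{for }|x|\le3/r .
\end{equation}
In particular $\Gamma_r\to\Gamma_0$ in operator norm on $L^\infty(B_1)$ and on $L^2(B_1)$.

Let $\Y$ be the space of homogeneous harmonic polynomials of degree $k$, with the inner product of $L^2(\mathbb S^{n-1})$. Let $\PP$ be the space of all polynomials of degree at most $2k$. Let $P$ be the projection, on each sphere about the origin, onto the spherical harmonics of degree less than $k$. Since $P$ fixes the polynomials of degree less than $k$,
\begin{equation}\label{e:Taylor}
\|(1-P)h\|_{L^\infty(B_1)}\le C\|\nabla^kh\|_{L^\infty(B_1)}.
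\end{equation}
For $Y\in\Y$ and $x\neq0$, Hobson's formula gives $Y(\partial)\Gamma_r=\zeta_rY$, where $\zeta_r=(|x|^{-1}\partial_{|x|})^k\Gamma_r$ is radial. Note that $\zeta_0$ is a nonzero multiple of $|x|^{-\beta}$, where
\[
\beta=2k+n-2 .
\]

\begin{lemma}\label{l:cell}
For all small $r\ge0$ there is a radial $v=v_r\in L^\infty$, supported in $B_{1/2}$ and continuous in $r$, with the following properties.
\begin{enumerate}
\item[(a)] For each bounded wave $h$ in $B_1$ there is a function $\D h$, supported in $B_{1/2}$ and linear in $h$, such that $(H_r+v)(Ph+\D h)=0$ and $\|\D h\|_\infty\le C\|h\|_\infty$.
\item[(b)] For each $Y\in\Y$ there is a solution $\phi_Y$ of $(H_r+v)\phi_Y=0$ which is a radial function times $Y$ and equals $\zeta_rY$ outside $B_{1/2}$.
\item[(c)] For $r=0$ the $\phi_Y$ are the only solutions which tend to zero at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
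Put $\tau=\log|x|$, $\alpha_l=l+\frac{n-2}2$ and $U(\tau)=|x|^2v$. In degree $l$, write the radial part of a solution as $|x|^{1-n/2}y_l(\tau)$. The equation becomes
\[
y_l''=(\alpha_l^2+U-Er^2e^{2\tau})\,y_l ,
\]
and the solution which is regular at the origin satisfies $y_l\sim e^{\alpha_l\tau}$ at $-\infty$. We take $U$ supported in $\tau\le-1$. Then (a) and (b) amount to prescribing the $k+1$ lines spanned by $(y_l,y_l')(-1)$, $0\le l\le k$. The prescribed lines depend continuously on $r$.

First let $r=0$. For parameters $A,T>0$ and $c\in\R^{k+1}$, set
\[
U(\tau)=\sum_{j=0}^kc_jU_j(\tau+T+1)-A\,\mathbf 1_{[-T-1,-1]}(\tau),
\]
where the $U_j$ are bounded and supported in $[-1,0]$. At $c=0$, the derivative of $(y_l'/y_l)(-T-1)$ with respect to $c_j$ is $\int U_je^{2\alpha_l\tau}d\tau$. The exponentials are linearly independent, so we can choose the $U_j$ to make this matrix the identity. The map from $c$ to the lines at $\tau=-T-1$ is then a diffeomorphism of a small ball onto an open subset of $(\R P^1)^{k+1}$, and it does not depend on $T$.

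Choose $A\in(\alpha_k^2,\alpha_{k+1}^2)$ so that the numbers $\omega_l=(A-\alpha_l^2)^{1/2}$, $l\le k$, are rationally independent. This excludes only countably many $A$, since the $\omega_l$ are linearly independent analytic functions of $A$. On $[-T-1,-1]$ the vector $(\omega_ly_l,y_l')$ rotates by the angle $\omega_lT$. By Kronecker's theorem, some $T$ and some $c$ in the small ball give exactly the prescribed lines.

For $l>k$ we have $\alpha_l^2+U>0$, so $y_l$ is positive and increasing, and it is not the decaying solution. For $l<k$ the regular solution is a harmonic polynomial outside $B_{1/2}$. This proves (c). For small $r>0$ we keep $A$ and $T$, and adjust $c$ by the implicit function theorem.
\end{proof}

The distribution $\phi_Y-Y(\partial)\Gamma_r$ has compact support, and $H_r$ maps it to $-v\phi_Y-Y(\partial)\delta_0$. Hence, for every wave $h$ in $B_1$,
\begin{equation}\label{e:phi}
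\phi_Y=-\Gamma_r(v\phi_Y),\qquad\int v\phi_Yh=(-1)^{k+1}Y(\partial)h(0).
\end{equation}

\begin{lemma}\label{l:tune}
Let $r\ge0$ be small.
\begin{enumerate}
\item[(a)] There are bounded functions $\theta_Y$, supported in $B_1\setminus B_{1/2}$, linear in $Y\in\Y$ and continuous in $r$, which annihilate all bounded waves in $B_1$ and satisfy $\int\theta_Y\phi_{Y'}=\langle Y,Y'\rangle$.
\item[(b)] Given linear functionals $f_0,f_1,f_2$ on $\PP$, there is a function $w$, supported in $B_1\setminus B_{1/2}$ and linear in $(f_0,f_1,f_2)$, such that $\|w\|_\infty\le C\sum\|f_i\|$ and
\[
\int w\,\zeta_r^i\,\pi=f_i(\pi)\qquad\text{for }\pi\in\PP,\ i=0,1,2 .
\]
\item[(c)] There is a nonnegative form $\mathsf A(Y,Y')=\sum_iY(\omega_i)Y'(\omega_i)$ on $\Y$, with $\omega_i\in\mathbb S^{n-1}$, whose kernel is spanned by a unit vector $Y_0$ such that $Y_0(\partial)^2\Gamma_0(e_2)\ne0$.
\end{enumerate}
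\end{lemma}

\begin{proof}
(a) The component of degree $k$ of a wave has the form $j_r(|x|)Y$, where $j_r$ is continuous in $r$ and $j_0=1$. Since $j_r$ and $\zeta_r$ are linearly independent on $(\frac12,1)$, we can take for $\theta_Y$ a suitable radial function times $Y$.

(b) Since $\beta>2k$, the spaces $\PP$, $\zeta_0\PP$ and $\zeta_0^2\PP$ involve disjoint ranges of degrees of homogeneity. Their sum is therefore direct on the annulus. The same holds for small $r$, with a uniformly invertible Gram matrix, and we take $w$ in this sum.

(c) Choose $\dim\Y-1$ points $\omega_i$ whose evaluations are independent on $\Y$. The kernel of $\mathsf A$ is then a line $\R Y_0$. Suppose that $Y_0(\partial)^2\Gamma_0$ vanished on $\R^n\setminus\{0\}$. Taking Fourier transforms, we would find that $|\xi|^2$ divides $Y_0^2$. Being irreducible, it would divide $Y_0$, which is impossible for a nonzero harmonic polynomial. It remains to rotate the points $\omega_i$.
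\end{proof}

\section{Definition of the rings}\label{s:rings}

Let $\CC$ be a circle centered at the origin, with radius $\varrho\in[R_0,R]$, and let $\CC^\rho$ be its $\rho$-neighborhood. A \emph{probe of order $m$} on $\CC$ is a functional
\[
\ell(h)=\sum_{i=1,2}\ \sum_{|\alpha|\le m}c_{i\alpha}\,\partial^\alpha h(x_i),\qquad x_1,x_2\in\CC,\quad|c_{i\alpha}|\le1 .
\]
In Sections \ref{s:rings}--\ref{s:wells} we use the kernel $\Gamma$ in place of $G$, and we write $\M^\Gamma_p$ and $T^\Gamma_p$ for the corresponding objects.

\begin{proposition}\label{p:ring}
For every $m\ge1$ there are constants $a\ge10$, $\rho_0>0$ and $C$ with the following property. Let $\ell$ be a probe of order $m$ on $\CC$, let $0<\rho\le\rho_0$, and let $\rho^a\le|t|\le\rho^{-1}$. Then there is a bounded $p$, supported in $\CC^{\rho/2}$ and regular for $\Gamma$, such that $\|p\|_{L^1}+\|p\|_{L^s}\le\rho$ and, for all waves $h,h'$ in $\CC^\rho$ which are bounded by $1$,
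\begin{align}
|T^\Gamma_p(h,h')-t\,\ell(h)\ell(h')|&\le\rho|t|,\label{e:r1}\\
\|\M_p^\Gamma h\|_X&\le\rho\qquad\text{if }|t|=\rho^a.\label{e:r2}
\end{align}
In case {\rm(A)}, $p$ is a sum of wells whose radii are as small as we wish. In case {\rm(B)}, $\|p\|_\K\le C$.
\end{proposition}

Until the end of Section \ref{s:estimates} we are in case (B), so that $n-2s>\frac12$.

\subsection{The parameters}
Fix $0<\sigma\le\frac1{100}$ with
\begin{equation}\label{e:sigma}
(2m+2)\sigma<1,\qquad(2-4\sigma)(n-2s)>1+s\sigma .
\end{equation}
For a large integer $k>m$ we put $a=k(2-6\sigma)/\sigma$ and
\begin{gather*}
N=\lceil\rho^{-1/\sigma}\rceil,\qquad r=N^{-2+4\sigma},\qquad\lambda=N^{-k},\\
\delta=\lambda^{3/2},\qquad\kappa=\lambda^{2-7\sigma},\qquad g=(|t|\kappa r^{2-n})^{1/2}.
\end{gather*}
We shall also use the abbreviations
\[
D=\frac{2\varrho}r\sin\frac\pi N,\qquad J=D^{-\beta},\qquad\chi=(r/\rho)^k,\qquad\omega=\delta+g .
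\]

We write $A\preceq A'$, or $A=\OO(A')$, if $|A|\le N^cA'$ for all large $N$, with an exponent $c$ which depends \emph{only on $n$ and $m$}. The threshold for $N$, and ordinary constants $C$, may depend on $k$. Only finitely many exponents $c$ occur below. We choose $k$ so large that every quantity shown to be $\OO(\lambda^{\sigma/2})$ is at most $N^{-1}$, and after that we choose $\rho_0$.

Since $D$ is comparable to $N^{1-4\sigma}$ and $\lambda^{2-6\sigma}\le|t|\le N$, we have
\begin{gather*}
D^{-k}\preceq\lambda^{1-4\sigma}\preceq D^{-k},\qquad J\preceq\lambda^{2-8\sigma}\preceq J,\qquad\chi\le\lambda^{2-5\sigma},\\
\lambda^{2-13\sigma/2}\le g\preceq\lambda^{1-7\sigma/2}.
\end{gather*}
Comparing exponents, we obtain
\begin{align}
&J+\chi\preceq\omega\preceq D^{-k},&&\kappa+\omega D^{-k}+J^2/\delta\preceq\lambda^{\sigma/2}J,\label{e:p1}\\
&\chi+\omega D^{-k}\preceq\lambda^\sigma g,&&\chi+\omega^2+g^2/J\preceq\lambda^\sigma|t|.\label{e:p2}
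\end{align}

\subsection{The potential}
We may assume that $\CC$ lies in the plane of $e_1,e_2$. We dilate space by $1/r$. Let $O$ be the rotation of that plane by $2\pi/N$, and set $y_j=O^j(\varrho e_1/r)$ for $j\in\mathbb Z/N$. Consecutive points are at distance $D$. We identify the cell $B^j=B_1(y_j)$ with $B_1$ by $x\mapsto y_j+O^jx$. The index $j$ marks the objects of Section \ref{s:cells} after this identification.

Let $\ell'$ be obtained from $\ell$ by moving $x_1,x_2$ to the nearest of the points $ry_j$. In the dilated variables $\ell'=\sum_j\ell_j$, where $\ell_j$ is a combination of derivatives of order at most $m$ at $y_j$, with coefficients bounded by $Cr^{-m}$.

Let $z$ be a real parameter with $|z|\le CJ$, to be chosen later. Multiplication by $Y_0$ is injective on polynomials. Hence Lemma \ref{l:tune}(b) gives functions $w_j$, continuous in $z$, with $\|w_j\|_\infty\preceq\omega$, such that in the coordinates of $B^j$
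\begin{align}
\int w_j\,\pi&=0&&\text{for }\pi\in\PP,\label{e:w0}\\
\int w_j\,\phi_{Y_0}\pi&=g\sqrt N\,\ell_j(\pi)&&\text{for }\deg\pi<k,\label{e:w1}\\
\int w_j\,\phi_Y\phi_{Y'}&=\delta\mathsf A(Y,Y')-z\langle Y,Y'\rangle&&\text{for }Y,Y'\in\Y.\label{e:w2}
\end{align}
We define
\[
\tilde p=\sum_j(v_j+w_j),\qquad p(x)=r^{-2}\tilde p(x/r).
\]

\section{Estimates on the rings}\label{s:estimates}

We prove Proposition \ref{p:ring} in case (B), with $\rho/2$ in place of $\rho$ on the right hand sides of \eqref{e:r1} and \eqref{e:r2}.

\medskip
{\bf Step 1. Reduction to a matrix.} Let $\mathcal S=L^\infty(\bigcup B^j)$ and $\mathcal W=\Gamma_r\mathcal S$. Elements of $\mathcal W$ are measured by their supremum on the cells, and adjoints refer to the pairing $\int f\psi$ of $\mathcal S$ with $\mathcal W$. The operator
\[
L=H_r+\tilde p:\mathcal W\to\mathcal S,\qquad L(\Gamma_rf)=f+\tilde p\,\Gamma_rf,
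\]
is symmetric. The functions $\phi_{jY}$ belong to $\mathcal W$ by \eqref{e:phi}. So do the functions $\D_jh$, because they are compactly supported in $B^j$ and $H_r\D_jh$ is bounded. For a wave $h$ in $B^j$, Lemma \ref{l:cell}(a) gives
\begin{equation}\label{e:dress}
(H_r+\tilde p)(h+\D_jh)=v_j(1-P_j)h+w_jh\qquad\text{in }B^j.
\end{equation}

Define $\Theta:\Y^N\to\mathcal S$ and $\Phi:\Y^N\to\mathcal W$ by sending the vector $Y$ in the $i$th place to $\theta_{iY}$ and to
\[
\Phi_{iY}=\phi_{iY}+\sum_{j\ne i}\D_j\phi_{iY},
\]
respectively. By Lemma \ref{l:tune}(a), $\Theta^*\Phi=I$.

We claim that $Q=(L+\Theta\Theta^*)^{-1}$ exists and is bounded uniformly in $N$. Consider first a single cell with $w=0$ and $r=0$, and let $\psi$ be in the kernel of $L+\Theta\Theta^*$. Pairing with the $\phi_Y$ gives $\Theta^*\psi=0$, so $L\psi=0$. By Lemma \ref{l:cell}(c), $\psi=\phi_Y$ for some $Y$, and $Y=\Theta^*\psi=0$. Thus the operator is invertible, by the Fredholm alternative. For the ring, the operator $(L+\Theta\Theta^*)\Gamma_r$ on $\mathcal S$ differs by $o(1)$ from $N$ copies of this one. Indeed $r\to0$ and $\|w_j\|_\infty\to0$, and by \eqref{e:Gamma} the interaction between different cells has norm at most
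\[
C\sum_{j=1}^N(jD)^{2-n}\le CD^{-1}\log N .
\]
This proves the claim.

Put $F=L\Phi$. From $(L+\Theta\Theta^*)\Phi=F+\Theta$ we get
\begin{equation}\label{e:Z}
Q\Theta=\Phi-QF,\qquad\mathsf Z:=I-\Theta^*Q\Theta=\Phi^*F-F^*QF .
\end{equation}
If the symmetric matrix $\mathsf Z$ is invertible, then so is $L$, and
\begin{equation}\label{e:inverse}
L^{-1}=Q+Q\Theta\,\mathsf Z^{-1}\Theta^*Q .
\end{equation}

For $j\ne i$, \eqref{e:Gamma} gives $|\Phi_{iY}|\le CD^{-k}|Y|$ and $|\nabla^k\phi_{iY}|\le CJ|Y|$ on $B^j$. The function $L\Phi_{iY}$ equals $w_i\phi_{iY}$ on $B^i$, and on $B^j$ it is given by \eqref{e:dress} with $h=\phi_{iY}$. Hence $F=\OO(\omega)$, by \eqref{e:Taylor} and \eqref{e:p1}. Note that $v_j\phi_{jY'}$ is orthogonal to the range of $P_j$. Using \eqref{e:w2} we conclude that
\begin{equation}\label{e:Z2}
\mathsf Z=\delta\mathsf A+\mathsf K-z+\OO(\omega D^{-k}).
\end{equation}
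Here $\mathsf A$ acts on each copy of $\Y$, and $\mathsf K$ has zero diagonal blocks and off-diagonal entries $\int v_j\phi_{jY'}\phi_{iY}$. By \eqref{e:phi} and \eqref{e:Gamma}, $\mathsf K$ is symmetric and its $(i,j)$ block is bounded by $C|y_i-y_j|^{-\beta}$. Thus $\|\mathsf K\|\le CJ$.

\medskip
{\bf Step 2. The collective mode.} The compression of $\mathsf K$ to $\ker\mathsf A=(\R Y_0)^N$ is a symmetric circulant matrix. By \eqref{e:phi} its entries are
\[
k_j=(-1)^{k+1}\,Y_0(\partial)\,(Y_0\circ O^{-j})(\partial)\,\Gamma_r(y_0-y_j),\qquad j\neq0 .
\]
We have $|k_j|\le CJ|j|^{-\beta}$ for $0<|j|\le N/2$. Since $rD\to0$, for each fixed $j$
\[
J^{-1}k_j\longrightarrow c_0|j|^{-\beta},\qquad c_0=(-1)^{k+1}Y_0(\partial)^2\Gamma_0(e_2)\ne0 .
\]
As $\beta\ge5$, dominated convergence gives $\sum_{|j|\ge2}j^2|k_j|\le|k_1|$ for large $N$. The eigenvalues of the circulant are $\hat k(\vartheta)=\sum_jk_j\cos j\vartheta$, with $\vartheta\in\frac{2\pi}N\mathbb Z$. From $1-\cos j\vartheta\le j^2(1-\cos\vartheta)$ we obtain
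\[
|\hat k(0)-\hat k(\vartheta)|\ge|k_1|(1-\cos\vartheta).
\]

Write $\delta\mathsf A+\mathsf K=\mathsf M_0+\mathsf M_1$, where $\mathsf M_0$ is block diagonal and $\mathsf M_1$ is off-diagonal with respect to $\ker\mathsf A$ and its orthogonal complement. On the complement, $\mathsf M_0\ge\delta/C$. Hence $\hat k(0)$ is a simple eigenvalue of $\mathsf M_0$, with eigenvector
\[
\mathsf e_0=N^{-1/2}(Y_0,\dots,Y_0),
\]
and its distance from the rest of the spectrum is at least $\Upsilon=J/(CN^2)$.

The spectra of the two blocks of $\mathsf M_0$ are $\delta/C$ apart. In an eigenbasis we can therefore solve $[\mathsf M_0,\mathsf X]=\mathsf M_1$ with an antisymmetric $\mathsf X=\OO(J/\delta)$. Expanding the exponentials and using \eqref{e:Z2} and \eqref{e:p1}, we find
\[
e^{\mathsf X}\mathsf Ze^{-\mathsf X}=\mathsf M_0-z+\OO(J^2/\delta+\omega D^{-k})=\mathsf M_0-z+\OO(\lambda^{\sigma/2}\Upsilon).
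\]
Consequently, for $|z-\hat k(0)|\le\Upsilon/4$ the matrix $\mathsf Z$ has exactly one eigenvalue in $[-\Upsilon/2,\Upsilon/2]$. This eigenvalue is continuous in $z$ and takes all values in $[-\Upsilon/8,\Upsilon/8]$. Since $\kappa\preceq\lambda^{\sigma/2}\Upsilon$, we can \emph{choose $z$ so that it equals $-\kappa\operatorname{sign}t$}. Then $p$ is regular for $\Gamma$, and
\begin{equation}\label{e:Zinv}
\mathsf Z^{-1}=-\frac{\operatorname{sign}t}\kappa\,\mathsf e\otimes\mathsf e+\OO(J^{-1}),\qquad\mathsf e=\mathsf e_0+\OO(\lambda^{\sigma/2}).
\end{equation}

\medskip
{\bf Step 3. The response.} Let $h,h'$ be as in the proposition. In the dilated variables $|\nabla^jh|\le C(r/\rho)^j$ on the cells, for $j\le k$. Put
\[
\tilde h=h+\sum_j\D_jh,\qquad f=H_r(\tilde h-h)+\tilde p\,\tilde h=\sum_j\big(v_j(1-P_j)h+w_jh\big),
\]
and define $\tilde h'$ and $f'$ likewise. Then $f=\OO(\omega)$. With $\psi=L^{-1}f$, the function $u=\tilde h-\psi$ solves $u+\Gamma_r(\tilde pu)=h$. Since $H_r\D_jh$ annihilates waves,
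\begin{align*}
\int\tilde pu\,h'=\int h'H_r\psi&=\int\tilde h'(f-\tilde p\psi)-\int\psi\,H_r(\tilde h'-h')\\
&=\int f\tilde h'-\int f'L^{-1}f .
\end{align*}
By \eqref{e:Taylor} and \eqref{e:w0}, $\int f\tilde h'=\OO(\chi)$. Set $\mathsf b=\Theta^*Qf$ and $\mathsf b'=\Theta^*Qf'$. Then \eqref{e:inverse} gives
\begin{equation}\label{e:resp}
\int\tilde pu\,h'=-\mathsf b'\cdot\mathsf Z^{-1}\mathsf b+\OO(\chi+\omega^2).
\end{equation}

By \eqref{e:Z}, $\mathsf b=\Phi^*f-F^*Qf$. Its component at $(j,Y)$ is therefore
\[
\int w_j\phi_{jY}h+\OO(\chi+\omega D^{-k}).
\]
We replace $h$ by its Taylor polynomial of degree $k-1$ at $y_j$, with an error $\OO(\chi)$. The remaining integral is a value of the functional $f_1$ used to define $w_j$, which we take of norm $\OO(g)$. By \eqref{e:w1} and \eqref{e:p2},
\[
\mathsf b=\OO(g),\qquad\mathsf b\cdot\mathsf e_0=g\,\ell'(h)+\OO(\lambda^\sigma g).
\]
Insert this and \eqref{e:Zinv} in \eqref{e:resp}. Undoing the dilation multiplies the integral by $r^{n-2}$, and $r^{n-2}g^2/\kappa=|t|$. In view of \eqref{e:p2},
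\[
T_p^\Gamma(h,h')=t\,\ell'(h)\ell'(h')+\OO(\lambda^{\sigma/2}|t|).
\]
Interior estimates give $|\ell'(h)\ell'(h')-\ell(h)\ell(h')|\le CN^{-1}\rho^{-2m-1}$, which is $o(\rho)$ by \eqref{e:sigma}. This proves \eqref{e:r1}.

\medskip
{\bf Step 4. The norms.} The potential $p$ is bounded by $Cr^{-2}$ and is supported in $N$ balls of radius $r$. Hence
\[
\|p\|_{L^1}\le CNr^{n-2}\le CN^{-1+4\sigma},\qquad\|p\|_{L^s}^s\le CNr^{n-2s},
\]
and both norms are $o(\rho)$ by \eqref{e:sigma}. The Kato norm is invariant under our dilation, so $\|p\|_\K\le C(1+D^{-1}\log N)\le C$.

If $|t|=\rho^a$, then $g\preceq\lambda^{2-13\sigma/2}$ and $\mathsf Z^{-1}\mathsf b=\OO(g/\kappa)=\OO(\lambda^{\sigma/2})$. By \eqref{e:inverse}, $|u|\le C$ on the cells. In the original variables this gives
\[
\|pu\|_{L^1}\le C\|p\|_{L^1},\qquad\|pu\|_{H^{-1}}^2\le\int|pu|\,\Gamma_0|pu|\le C\|p\|_{L^1}\|p\|_\K ,
\]
and \eqref{e:r2} follows.\qed

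\section{Concentration into wells}\label{s:wells}

We now prove Proposition \ref{p:ring} in case (A). Let $p$ be the ring given by Section \ref{s:estimates} for the exponent $1<\frac n2-\frac14$. It is fixed in this section, and constants may depend on it. Let $\Omega\subset\CC^{\rho/2}$ be a finite union of dyadic cubes containing $\operatorname{supp}p$. Divide it into cubes $\Omega_i$ of small side $\xi$, with centers $x_i$, and put $a_i=\int_{\Omega_i}p$.

\medskip
{\bf Step 1. One well.} If $a_i\neq0$, let $p_i=-c_ir_i^{-2}\mathbf 1_{B_{r_i}(x_i)}$, and otherwise let $p_i=0$. For bounded $\varphi$, denote by $\M_i\varphi$ the solution of $\mu=p_i(\varphi-\Gamma\mu)$. After dilation this equation reads
\[
(\Gamma_{r_i}-c_i^{-1})(r_i^2\mu)=\varphi\qquad\text{in }L^2(B_1).
\]
The largest eigenvalue of $\Gamma_0$ on $L^2(B_1)$ is simple and has a positive eigenfunction. For small $r$, let $\gamma_r$ and $\psi_r$ be the corresponding eigenvalue and normalized eigenfunction of $\Gamma_r$. Define $c_i$ by
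\[
r_i^{n-2}\Big(\int\psi_{r_i}\Big)^2=a_i\,(\gamma_{r_i}-c_i^{-1}).
\]
As $r_i\to0$ we have $c_i^{-1}\to\gamma_0$, and the rest of the spectrum stays away from this value. So for all sufficiently small $r_i<\xi/4$ we have $c_i\le C(n)$ and
\begin{equation}\label{e:well}
\Big\|\M_i\varphi-a_im_i\int m_i\varphi\Big\|_{L^1}\le\xi^{n+1}\|\varphi\|_\infty ,
\end{equation}
where $m_i$ is the probability density on $B_{r_i}(x_i)$ obtained by rescaling $\psi_0$. We take the $r_i$ to be distinct powers of $2$. Then $p'=\sum p_i$ is a sum of wells, and its norms in $L^1$ and $L^s$ tend to zero with the radii.

\medskip
{\bf Step 2. All the wells.} Define two operators on $L^\infty(\Omega)$ by setting, on $\Omega_i$,
\[
K\varphi=\sum_{j\ne i}\Gamma\M_j\varphi,\qquad\Pi\varphi=\int m_i\varphi .
\]
The equation $u'+\Gamma(p'u')=h$ is equivalent to $p_iu'=\M_i\varphi$, where $(I+K)\varphi=h$. We claim that
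\[
K=\Gamma p\,\Pi+O(\xi).
\]
Indeed, by \eqref{e:well}, a cube $\Omega_j$ not adjacent to $\Omega_i$ contributes at most $C\xi^{n+1}|x_i-x_j|^{1-n}$ to the difference, and the remaining cubes contribute $O(\xi^2)$.

The operator $\Gamma p$ maps $L^\infty$ into the Lipschitz functions, so $\Pi\,\Gamma p=\Gamma p+O(\xi)$. Since $I+\Gamma p$ is invertible, $I+\Pi\,\Gamma p$ has a uniformly bounded inverse for small $\xi$. By the identity $(I+AA')^{-1}=I-A(I+A'A)^{-1}A'$ the same holds for $I+\Gamma p\,\Pi$, and hence for $I+K$. In particular $p'$ is regular.

Let $u$ be the solution for $p$. It is Lipschitz on $\Omega$, so $(I+K)u=h+O(\xi)$ and $\varphi=u+O(\xi)$. Now \eqref{e:well} gives, uniformly for waves $h,h'$ bounded by $1$ in $\CC^\rho$,
\[
T^\Gamma_{p'}(h,h')=T^\Gamma_p(h,h')+O(\xi),\qquad\|p'u'\|_{L^1}\le\|pu\|_{L^1}+O(\xi).
\]
For small $\xi$ the potential $p'$ has all the required properties.\qed

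\section{Proofs of Propositions \ref{p:start} and \ref{p:stage}}\label{s:props}

\subsection{Adding rings to a potential}
We use the multiple scattering equations of Foldy \cite{Foldy}. Let $q$ be regular, with compact support in $B_{R'}$, and let $u_h$ denote its solutions. Let $p_1,\dots,p_M$ be given by Proposition \ref{p:ring}. Suppose that they are supported in open sets $U_1,\dots,U_M\subset B_R$ whose closures are disjoint from each other and from $\overline B_{R'}$. Put $p=\sum p_i$.

Let $u$ solve \eqref{e:int} for $q+p$, and put $\mu_i=p_iu$ and $\mu=\sum\mu_i$. Then $qu=\M_q(h-G\mu)$ and $\mu_i=\M^\Gamma_{p_i}h_i$, where $h_i=u+\Gamma\mu_i$ is a wave in $U_i$. Substituting the first identity in \eqref{e:int} and using \eqref{e:outside}, we get
\begin{equation}\label{e:Foldy}
h_i(x)=u_h(x)+\sum_jT^\Gamma_{p_j}\big(h_j,K_{ij}(x,\cdot)\big)\qquad\text{for }x\in U_i ,
\end{equation}
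where
\[
K_{ij}(x,y)=T_q(G_x,G_y)-\begin{cases}G(x,y)&\text{if }i\ne j,\\ S(x,y)&\text{if }i=j.\end{cases}
\]
These kernels are bounded waves in each variable on $U_i\times U_j$. If the homogeneous system \eqref{e:Foldy} has only the trivial bounded solution, then $q+p$ is regular. In that case, again by \eqref{e:outside},
\begin{equation}\label{e:update}
T_{q+p}(h,h')=T_q(h-G\mu,h')+\int\mu h'=T_q(h,h')+\sum_iT^\Gamma_{p_i}(h_i,u_{h'}).
\end{equation}

\subsection{Proof of Proposition \ref{p:start}}
Let $\mathcal X$ be the Hilbert space of square integrable waves in $B_{R_1}$. The restriction from $\mathcal X$ to $\HH_{R_0}$ is compact. Hence $T_*-T_V$ is a norm limit of finite sums of forms $\pm\varphi\otimes\varphi$ with $\varphi\in\mathcal X^*$. It therefore suffices to prove the following claim and to apply it finitely many times.

\emph{If $q$ is regular, with compact support in $B_{R'}$, where $R_0\le R'<R_1$, then one ring in $\{R'<|x|<R_1\}$, of arbitrarily small $L^s$ norm, changes $T_q$ by $\pm\varphi\otimes\varphi$ up to an arbitrarily small error.}

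Choose a circle $\CC$ in this shell and a point $x_1\in\CC$. If $u_h$ vanishes to infinite order at $x_1$, then it vanishes in the shell, and $h=0$ by \eqref{e:Green}. The functionals $h\mapsto\partial^\alpha u_h(x_1)$ thus span a dense subspace of $\mathcal X^*$. So we may assume that the form to be added is $t'\ell(u_h)\ell(u_{h'})$, where $\ell$ is a probe of some order and $t'\in\R$.

Fix a neighborhood $U_1$ of $\CC$ with closure in the shell, and a number $t\ne0$. Take the ring of Proposition \ref{p:ring} and let $\rho\to0$. By \eqref{e:r1}, the system \eqref{e:Foldy} converges in operator norm to
\[
h_1(x)=u_h(x)+t\,\ell(h_1)\,\ell\big(K_{11}(x,\cdot)\big).
\]
Put $c=(\ell\otimes\ell)K_{11}$. If $tc\ne1$, the limit system is invertible and $\ell(h_1)=\ell(u_h)/(1-tc)$. Thus $q+p$ is regular for small $\rho$, and by \eqref{e:update}
\[
T_{q+p}(h,h')-T_q(h,h')\longrightarrow\frac t{1-tc}\,\ell(u_h)\ell(u_{h'})
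\]
in the norm of forms on $\mathcal X$. The numbers $t/(1-tc)$ are dense in $\R$, and the claim follows.\qed

\subsection{Proof of Proposition \ref{p:stage}}
{\bf Step 1. The parameters.} Let $a$ be given by Proposition \ref{p:ring} for $m=1$. Set
\[
\rho=\eps^{1/a},\qquad\eta=\rho^{1/(200n^3)},\qquad\xi=\eta^{4n},\qquad d=\xi^{2n}.
\]
This defines $\gamma$. Given any constant $C$, for small $\eps$ we have
\begin{equation}\label{e:losses}
Cd^{-10n}\le\rho^{-1/2},\qquad\rho^{1/2}\le\eta^n .
\end{equation}
Let $h,h'$ lie in the unit ball of $\HH_{R'+4\eta}$. Since $\|T_q\|_{R'}\le\|T_*\|_{R_0}+1$, formula \eqref{e:outside} gives
\begin{equation}\label{e:uh}
|\nabla^ju_h|\le C\eta^{2-n-j}\qquad\text{on }\{R'+\eta\le|x|\le R'+3\eta\},\quad j\le2 .
\end{equation}
The constants here and below do not depend on $q$.

\medskip
{\bf Step 2. Decomposition of the error.} Let $\Sigma=\partial B_{R'+2\eta}$ and $\mathbf u_h=(u_h,\nabla u_h)$. Inserting \eqref{e:Green} in both arguments of $T_*-T_q$, we obtain
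\[
(T_*-T_q)(h,h')=\iint_{\Sigma\times\Sigma}\mathbf u_h(y)\cdot e(y,y')\,\mathbf u_{h'}(y'),
\]
where the matrix $e$ satisfies $e(y,y')=e(y',y)^T$ and $|e|\le C\eps\eta^{2-2n}$.

Divide $\Sigma$ into at most $C\xi^{1-n}$ pieces of diameter at most $\xi$, and freeze $\mathbf u_h$ and $\mathbf u_{h'}$ at one point of each piece. By symmetry and polarization, the result is a sum of at most $C\xi^{2-2n}$ terms
\[
\tfrac c4\big[(\varphi+\varphi')^{\otimes2}-(\varphi-\varphi')^{\otimes2}\big](u_h,u_{h'}).
\]
Here each of $\varphi,\varphi'$ evaluates a function or a first derivative at a point of $\Sigma$. The coefficients satisfy $|c|\le C\eps(\xi/\eta)^{2n-2}\le\eps$ and $\sum|c|\le C\eps\eta^{2-2n}$.

We thus have $M\le C\xi^{2-2n}\le d^{-1}$ forms $t_i\,\ell_i\otimes\ell_i$, where $t_i=\pm\eps$ and $\ell_i$ is a probe of order one. Move the two points of $\ell_i$ radially outwards by $3id$, which is at most $\xi$, and keep the name $\ell_i$. By \eqref{e:uh}, freezing and moving the points cost at most $C\eps\eta^{2-2n}\cdot\xi\eta^{1-2n}$. Therefore
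\begin{equation}\label{e:decomp}
\Big|(T_*-T_q)(h,h')-\sum_{i=1}^Mt_i\,\ell_i(u_h)\ell_i(u_{h'})\Big|\le C\eps\eta^3 .
\end{equation}

The two points of $\ell_i$ lie on a great circle $\CC_i$ of the sphere of radius $R'+2\eta+3id$. The sets $U_i=\CC_i^\rho$ are at mutual distance at least $d$. Let $p_i$ be given by Proposition \ref{p:ring} for $\ell_i$ and $t_i$, and let $p=\sum p_i$.

\medskip
{\bf Step 3. The new error.} We have $|K_{ij}|\le Cd^{4-2n}$. By \eqref{e:r1} and interior estimates, $T^\Gamma_{p_i}$ has norm at most $C\eps\rho^{-2}$ on bounded waves in $U_i$. So the operator on the right of \eqref{e:Foldy} has norm at most
\[
CMd^{4-2n}\eps\rho^{-2}\le\rho^7 .
\]
Hence $q+p$ is regular, and $|h_i-u_h|\le\rho^6$ on $U_i$. From \eqref{e:r1} and \eqref{e:uh} we get
\[
\big|T_{p_i}^\Gamma(h_i,u_{h'})-t_i\,\ell_i(u_h)\ell_i(u_{h'})\big|\le C\eps\rho\,\eta^{-2n}.
\]
By \eqref{e:losses}, the sum of these errors is at most $\eps\eta^3$. Together with \eqref{e:update} and \eqref{e:decomp}, this proves \eqref{e:st1}.

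\medskip
{\bf Step 4. The remaining estimates.} By \eqref{e:r2}, $\|\mu\|_X\le CM\rho\,\eta^{2-n}$. Moreover
\[
\M_{q+p}h-\M_qh=\mu-\M_q(G\mu),\qquad\|G\mu\|_{\HH_{R'}}\le C\eta^{2-n}\|\mu\|_{L^1}.
\]
Thus \eqref{e:st2} follows from \eqref{e:losses}. So does \eqref{e:st3}, whose left hand side is at most $M\rho$.

Let $\tilde q$ and $u$ be as in \eqref{e:st4}. Then $p_iu=\M^\Gamma_{p_i}\hat h_i$, where
\[
\hat h_i=-G((\tilde q-p_i)u)-S(p_iu)
\]
is a wave in $U_i$ bounded by $Cd^{2-n}\|\tilde qu\|_{L^1}$. We apply \eqref{e:r2}, sum over $i$ and use \eqref{e:losses}. This gives \eqref{e:st4}.

In case (A) we choose the wells of the different rings with distinct radii. In case (B) each point is at distance less than $d/2$ from at most one $U_i$. Hence $\|p\|_\K\le C+CM\rho d^{2-n}\le C$.\qed

\section{Proof of Theorem \ref{t:range}}\label{s:range}

By scaling we may assume $B=B_1$. We apply Theorem \ref{t:general} with $V=0$. As in the proof of Theorem \ref{t:main}, every solution in $B$ satisfies \eqref{e:int} for some $h\in\HH_R$, so the potential has the chosen type. It remains to select $G$ and $T_*$.

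\medskip
{\bf Step 1. The scattering matrix.} Choose $R_0<1$ with $\operatorname{supp}\mathfrak m\subset B_{R_0}\times B_{R_0}$, and regard $\mathfrak m$ as an operator from continuous functions to measures. After multiplying $\mathfrak m$ by a constant we have
\[
\mathbf S=I-2i\mathbf T,\qquad\mathbf T=\E^*\mathfrak m\,\E .
\]
The operator $\mathbf T$ is compact and normal. By unitarity, its nonzero eigenvalues $t$ satisfy $\operatorname{Im}(1/t)=1$. Choose $z$ with $\operatorname{Im}z=1$ which differs from all the numbers $1/t$. Then $\mathbf K=\mathbf T(I-z\mathbf T)^{-1}$ is self-adjoint, and
\[
G=\Gamma=\Gamma^+-z\operatorname{Im}\Gamma^+
\]
is a real radial fundamental solution. Put
\[
\mathfrak m_*=\mathfrak m+z\,\mathfrak m\,\E(I-z\mathbf T)^{-1}\E^*\mathfrak m,\qquad T_*(h,h')=\int h'\,d(\mathfrak m_*h).
\]
Then $\E^*\mathfrak m_*\E=\mathbf K$, and $T_*$ is bounded on $\HH_{R_0}$.

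We have $\mathfrak m_*=(I-z\,\mathfrak m\,\E\E^*)^{-1}\mathfrak m$, and both $\mathfrak m$ and the kernel of $\E\E^*$ are symmetric. Hence $T_*$ is symmetric. If $h=\E g$ is real, then $T_*(h,h)=\langle\mathbf Kg,g\rangle$ is real. Every real wave in $B_{R_0}$ is a locally uniform limit of such functions, namely the partial sums of its expansion in spherical harmonics. So $T_*$ is real on $\HH_{R_0}$.

Let $q$ be given by Theorem \ref{t:general}, and extend $h\mapsto u_h$ complex linearly. Then $\E^*(qu_{\E g})=\mathbf Kg$ for all $g$. The equation $u+\Gamma^+(qu)=\E g$ says that $u=u_{\E g'}$ with $g'=g-z\E^*(qu)$, that is, with $(I+z\mathbf K)g'=g$. This has the unique solution $g'=(I-z\mathbf T)g$, and then $\E^*(qu)=\mathbf Kg'=\mathbf Tg$. This proves (i).

\medskip
{\bf Step 2. The Dirichlet-to-Neumann map.} Let $G$ be the Dirichlet Green function of $-\Delta$ in $B_1$, and let $\Pi_l$ be the projection of $L^2(\partial B_1)$ onto the spherical harmonics of degree $l$. Since the kernel of $\mathbf A$ is real analytic, $\|\Pi_l\mathbf A\Pi_{l'}\|\le C\vartheta^{l+l'}$ for some $\vartheta<1$. Fix $R_0\in(\vartheta,1)$.

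A function $h\in\HH_{R_0}$ is a sum of homogeneous harmonic polynomials $h_l$ with $\|h_l\|_{L^2(\partial B_1)}\le CR_0^{-l}\|h\|_\infty$. Therefore
\[
T_*(h,h')=\sum_{l,l'}\langle\mathbf Ah_l,h'_{l'}\rangle
\]
is a bounded symmetric form on $\HH_{R_0}$. Let $q$ be the corresponding potential.

Let $h,h'$ be the harmonic extensions of $f,f'\in H^{1/2}(\partial B_1)$. A function is a solution which is $H^1$ near $\partial B_1$ and has trace $f$ exactly when it satisfies \eqref{e:int}. So there is one and only one such solution. Since $-\partial_\nu G$ is the Poisson kernel,
\[
\langle(\Lambda_q-\Lambda_0)f,f'\rangle=\int qu\,h'=T_*(h,h')=\langle\mathbf Af,f'\rangle .
\]
This proves (ii).\qed

\end{document}
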